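\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\e{\varepsilon}\def\al{\alpha}\def\la{\lambda}\def\La{\Lambda}\def\th{\theta}
\def\A{\mathcal A}\def\D{\mathcal D}\def\Ha{\mathcal H}\def\N{\mathcal N}\def\Sp{\mathcal S}\def\m{\mathfrak m}
\def\lp{\lessapprox}\def\Si{{S^\infty}}\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}
\title[Long-term regularity of 2D gravity waves]{Long-term regularity of 2D gravity waves with non-localized data: an $\e^{-12+}$ lifespan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional gravity water waves in infinite depth, with initial data on the real line of size $\e$ in the Sobolev space $H^N$ and with no decay assumption. We prove that, for large $N$, the solution remains regular and of size $O(\e)$ up to the time $\e^{-12+C/N}$. The longest lifespan known before was $\e^{-6}$, due to Deng, Ionescu and Pusateri. Our bound also exceeds the time $\e^{-8}$ conjectured by Ifrim and Tataru for one-dimensional focusing problems.

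High frequencies are controlled by an energy estimate with a weight built from the momentum density. The other frequencies are controlled by Hamiltonian normal forms and by bilinear space-time estimates at every scale of frequency separation.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The gravity water waves system}
An incompressible, inviscid, irrotational fluid fills the region $\{y<h(x,t)\}$ of the plane and moves under unit gravity, without surface tension. Let $\phi$ be the trace of the velocity potential on the surface and $G(h)$ the Dirichlet--Neumann operator. The free boundary Euler equations become
\begin{equation}\label{ww}
\partial_th=G(h)\phi,\qquad \partial_t\phi=-h-\frac{\phi_x^2}2+\frac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)},\qquad x\in\R.
\end{equation}
This is the Hamiltonian flow of $\Ha=\frac12\int h^2+\phi\,G(h)\phi\,dx$, see \cite{Za}. The components of the velocity on the surface are $B=(G(h)\phi+h_x\phi_x)/(1+h_x^2)$ and $V=\phi_x-Bh_x$. We set
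\[
\La=|\partial_x|^{1/2},\qquad u=h+i\La\phi,\qquad \N(t)=\|h\|_{H^N}+\|\La\phi\|_{L^2}+\|(V,B)\|_{H^{N-1/2}}.
\]
If $N>2$, data with $h,\phi\in H^N$ and $V,B\in H^{N-1/2}$ generate a unique local solution, continuous in these spaces \cite[Theorem 1.2]{ABZ}.

\subsection{Motivation and earlier results}
Small localized data lead to global solutions \cite{IP,AD}. Without localization there is no uniform pointwise decay, and one asks how long a solution of Sobolev size $\e$ survives. The absence of three-wave resonances gives the time $\e^{-2}$ \cite{Wu1,IP,AD,HIT}. Quartic integrability gives $\e^{-3}$ \cite{BFP,Wu2}. On the line, Zheng \cite{Zh} reached $\e^{-4}$ with Strichartz estimates. Deng, Ionescu and Pusateri \cite[Theorem 1.2]{DIP} combined such estimates with a quintic energy inequality and reached $\e^{-6}$, which to our knowledge is the best bound so far.

Ifrim and Tataru \cite{IT2} conjectured a lifespan $\e^{-8}$ for one-dimensional dispersive flows with conservative cubic nonlinearities, and proved it for semilinear and quasilinear Schr\"odinger flows \cite{IT2,IT3}. Ifrim, Pineau and Tataru \cite{IPT} recently proved global regularity for 3D gravity waves with non-localized data. They point to the $\e^{-8}$ conjecture as the relevant statement for \eqref{ww} and announce work on the 2D problem.

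\subsection{The main theorem}
We prove this conjecture for \eqref{ww} at high regularity, on a considerably longer time interval.

\begin{theorem}\label{main}
There is an absolute constant $\overline C$ such that the following holds for any integer $N\ge\overline C$. Assume that $h_0,\phi_0\in H^{N+1/2}(\R)$ satisfy
\begin{equation}\label{data}
\|h_0\|_{H^{N+1/2}}+\|\La\phi_0\|_{H^N}\le\e\le\e_0(N),
\end{equation}
with $\e_0(N)>0$ sufficiently small. Then the solution of \eqref{ww} with data $(h_0,\phi_0)$ exists on $[0,T_\e]$, where
\[
T_\e=\e^{-12+\overline C/N},\qquad\text{and}\qquad \sup_{t\in[0,T_\e]}\N(t)\le C_N\e.
\]
\end{theorem}

\subsubsection{Remarks and main ideas}
(1) {\it The hypotheses.} Assumption \eqref{data} is that of \cite{DIP} on the line, except that we need $N$ large instead of $N\ge7$. We have not computed $\overline C$, and we do not treat periodic waves.

(2) {\it Envelope solitons.} The modulation equation of \eqref{ww} is focusing. Its solitons of norm $\e$ have amplitude $\e^2$ and bandwidth $\e^2$, and do not decay. This suggests that an energy increment bounded by $\int\|u\|_{L^\infty}^3dt$, as in \cite{DIP}, cannot be used much beyond the time $\e^{-6}$. We use instead that waves with different frequencies cross each other only once. The Benjamin--Feir cancellation is not needed.

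(3) {\it High frequencies.} Short waves are slow, so the bulk of the solution passes through them. We capture this with a ghost weight in the sense of Alinhac \cite{Al}, built from the exact conservation law for the momentum. The coercivity of the momentum flux was exploited by Alazard, Ifrim and Tataru \cite{AIT} to prove local energy decay.

(4) {\it Bilinear estimates.} From Ifrim and Tataru \cite{IT2,IT4} we take the use of frequency localized densities, their quartic corrections, and interaction Morawetz functionals (see also \cite{PV}) to prove bilinear bounds that are uniform under translations. We apply these functionals only to separated frequencies, but at every relative separation $\th\gtrsim\e^2$. This recovers the bound $\|\cdot\|_{L^6_{t,x}}^6\lesssim T\e^{10}$ found in \cite{IT2} for model problems, and gives better bounds for $\th\gg\e^2$. Because the system is Hamiltonian, the sextic energy flux vanishes to second order on the diagonal. Together these two facts lower the energy increment from $T\e^{10}$ to $T\e^{14}$.

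(5) {\it What remains open.} One would like global regularity, or at least a lifespan $\e^{-n}$ for every $n$. We can neither prove nor disprove this, and we do not claim that the exponent $12$ is optimal. Our estimates for the sextic flux, and for the five-wave interactions between a narrow packet and a long wave, both stop at this exponent.

\subsection{Organization}
Section \ref{prelim} sets up the bootstrap and states two propositions, on high and on low frequencies. The first is proved in Section \ref{high}. The second is proved in Section \ref{modified}, using the normal form of Section \ref{nf} and the bilinear estimates of Section \ref{bil}. Section \ref{end} completes the proof of Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and the bootstrap assumption}
Let $\la=\e^{-100/N}$. Constants in $\lesssim$ may depend on $N$. We write $X\lp Y$ if $X\lesssim\la^CY$ with an \emph{absolute} constant $C$; in particular $\log(1/\e)\lp1$. We take $N$ so large that all such powers $\la^C$ are at most $\e^{-1/2}$, and then $\e$ small. With an absolute constant $C_1$ fixed after Lemma \ref{weight}, let
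\[
\la_1=\la^{C_1},\qquad \la_2=\la_1^2,\qquad\la_3=\la_2^4,\qquad\nu=\la_3^{-N}.
\]
Let $D=-i\partial_x$ and $\La(k)=|k|^{1/2}$. Fix an even cutoff $\varphi$, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$. Let $P_{\le\mu}=\varphi(D/\mu)$ and $P_\mu=P_{\le\mu}-P_{\le\mu/2}$.

Until Section \ref{end}, $(h,\phi)$ is a smooth solution on $[0,T]$ with data as in \eqref{data}, and
\begin{equation}\label{boot}
T\le\e^{-12},\qquad\sup_{t\in[0,T]}\N(t)\le\la\e.
\end{equation}

\subsection{Holomorphic coordinates}
We recall the formulation in \cite[Section 1]{HIT}. Let $P$ be the projection on negative frequencies, and call $f$ holomorphic if $Pf=f$. The surface is parametrized conformally by $\al+W(\al)$ and $Q$ is the complex potential. Both $W$ and $Q$ are holomorphic. With
\[
Y=\frac{W_\al}{1+W_\al},\qquad R=\frac{Q_\al}{1+W_\al},\qquad F=P\Big[\frac{Q_\al-\bar Q_\al}{|1+W_\al|^2}\Big]=R-P[R\bar Y-\bar RY],
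\]
the system \eqref{ww} is
\begin{equation}\label{WQ}
W_t+F(1+W_\al)=0,\qquad Q_t+FQ_\al-iW+P[|R|^2]=0.
\end{equation}
Differentiation gives the polynomial system of Dyachenko \cite{Dy},
\begin{equation}\label{YR1}
Y_t+FY_\al+(1-Y)F_\al=0,\qquad R_t+FR_\al-iY+(1-Y)\partial_\al P[|R|^2]=0.
\end{equation}
With $b=2\Re P[R(1-\bar Y)]$, $a=2\Im P[R\bar R_\al]$ and $\gamma=|1-Y|^2$, this can also be written
\begin{equation}\label{YR2}
Y_t+bY_\al+\gamma R_\al=2(1-Y)\Re P[R\bar Y_\al-\bar R_\al Y],\qquad R_t+bR_\al-i(1+a)Y=-ia.
\end{equation}
The functions $\Im W$, $\Re Q$, $R$ are the compositions of $h$, $\phi$, $V-iB$ with $\al+\Re W$. Since $\N$ is small, the usual product and composition estimates give
\begin{equation}\label{equiv}
\begin{gathered}
\|W\|_{H^N}+\|\La Q\|_{L^2}+\|u\|_{H^{N-1}}\lesssim\N\approx\|u\|_{L^2}+\|Y\|_{H^{N-1}}+\|R\|_{H^{N-1/2}},\\
\|Y-2iPh_x\|_{H^{N-4}}+\|R-2P\phi_x\|_{H^{N-4}}\lesssim\N^2.
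\end{gathered}
\end{equation}
Also $\Ha\approx\|u\|_{L^2}^2$ and $\N(0)\lesssim\e$. Our two main estimates hold for $t\in[0,T]$:

\begin{proposition}\label{PH}
$\|\mathbf 1_{|D|\ge\la_2}Y(t)\|_{H^{N-1}}+\|\mathbf 1_{|D|\ge\la_2}R(t)\|_{H^{N-1/2}}\lesssim\e$.
\end{proposition}

\begin{proposition}\label{PL}
$\|\mathbf 1_{1\le|D|\le\la_2}u(t)\|^2_{H^N}\lesssim\e^2+\la^C\e^4(1+T\e^{10})$, with $C$ absolute.
\end{proposition}

\subsection{Multilinear forms and symbols}
For $\iota\in\{\pm1\}^n$ let $\mathbb H_\iota=\{k\in\R^n:\sum\iota_jk_j=0\}$. We call $\iota$ \emph{balanced} if $\sum\iota_j=0$. A symbol is a function $m(\iota,k)$, $k\in\mathbb H_\iota$. With $z^{+}=z$ and $z^-=\bar z$ let
\[
\A[m](f_1,\dots,f_n)=(2\pi)^{1-n}\sum_\iota\int_{\mathbb H_\iota}m(\iota,k)\prod_j\widehat{f_j}(k_j)^{\iota_j}\,dk_1\cdots dk_{n-1},
\]
and $\A[m](f)=\A[m](f,\dots,f)$. Let $\|m\|_\Si$ be the sum over $\iota$ of the least mass of a measure whose Fourier transform equals $m$ on $\mathbb H_\iota$. This is an algebra norm, and linear substitutions do not increase it. The form $\A[m]$ is a superposition, of mass $\|m\|_\Si$, of the integrals $\int\prod_jf_j^{\iota_j}(x+y_j)\,dx$.

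The letter $L$ denotes convolution with a probability measure. The measure may change from line to line, but never depends on $t$ or on the real weights $\Theta$ used below. Multiplying the kernel by $y_1-y_2$ amounts to differentiating $m$ along $\mathbb H_\iota$. So, for any $i\ne j$,
\begin{equation}\label{move}
\big|\A[m](\Theta f_1,f_2,\dots)-\A[m](f_1,\Theta f_2,\dots)\big|\lesssim\|\nabla m\|_\Si\prod_{l\ne i,j}\|f_l\|_{L^\infty}\int|\Theta'|\,\big(L|f_i|^2+L|f_j|^2\big).
\end{equation}

\begin{definition}
A symbol is \emph{admissible} if it is supported where $\nu\le|k_j|\le2\la_3$ for all $j$, $\|m\|_\Si\lp1$, and $\|\nabla(m\,\zeta(\cdot/\mu))\|_\Si\lp\mu^{-1}$ for each fixed $\zeta\in C_0^\infty((\R\setminus0)^n)$ and all $\mu>0$.
\end{definition}

The Hamiltonian vector field of $\mathcal F$ is $X_{\mathcal F}=-2i\La\,\delta\mathcal F/\delta\bar u$, and $\{\mathcal F,\mathcal G\}=d\mathcal F\cdot X_{\mathcal G}$. For a real function $g(k)$ let $\Delta g=\sum\iota_jg(k_j)$ and $\mathcal Q_g(u)=\langle\La^{-1}g(D)u,u\rangle$. The quadratic part of $\Ha$ is $\Ha_2=\frac12\mathcal Q_\La$, and
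\begin{equation}\label{bracket}
\{\mathcal Q_g,\A[m]\}=\A[2i\,\Delta g\cdot m].
\end{equation}

\section{Energy estimates at high frequency}\label{high}

\subsection{Pointwise bounds}
Let $\kappa(\al)=\langle\al\rangle^{-1}\langle\e^{100}\al\rangle^{-1}$, so that $\|\kappa\|_{L^1}\lp1$ and $\kappa*\kappa\lp\kappa$. Define
\[
\varrho=\kappa*(|W|^2+|R|^2)+\e^{30}.
\]
Then $\varrho\lp\e^2$, $|\partial_\al^i\varrho|\lesssim\varrho$, $\varrho(\al)\lesssim\langle\al-\al'\rangle^2\varrho(\al')$, and $\kappa*\varrho^{j/2}\lp\varrho^{j/2}$ for $j=1,2$. If $|\eta|^l|\mathfrak b^{(l)}(\eta)|\le1$ for $\eta\ne0$ and $l\le2$, then
\begin{equation}\label{pt}
\big|\,|D|^s\mathfrak b(D)f\big|\lesssim\la^{s+2}\,\kappa*|f|+\e^{50}\|f\|_{H^{3N/4}},\qquad 0\le s\le N/10.
\end{equation}
Indeed, the dyadic pieces with $\e^{100}\le\mu\le\la$ have kernels bounded by $\mu^{s+1}\langle\mu\al\rangle^{-2}\lesssim\la^{s+1}\kappa$. The other frequencies are handled by Bernstein's inequality.

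We write $f=O_j$ if $f$ and its derivatives are $\lp\varrho^{j/2}$. We let $\Psi^d_j$ be the class of pseudodifferential operators whose symbols satisfy $|\partial_\al^i\partial_\xi^lp|\lp\varrho^{j/2}\langle\xi\rangle^{d-l}$. In both cases only a bounded number of derivatives, independent of $N$, is needed. By \eqref{pt}, $W,Y,R,\La R=O_1$, and expressions that are at least quadratic in these functions, formed with $P$ and $\partial_\al$, are $O_2$.

Since $\varrho$ is a temperate weight, the standard calculus applies \cite[Sections 18.5--18.6]{Ho}. Indices add under composition, and commutators of scalar operators gain one derivative. If $\mathcal T\in\Psi^0_j$ and $|s|\le1$, then $\varrho^{s-j/2}\mathcal T\varrho^{-s}$ has norm $\lp1$ on $L^2$.

\subsection{The weight}
\begin{lemma}\label{weight}
There are an absolute constant $C_0\ge1$ and a real function $w(\al,t)$ such that
\[
|w-1|\le1/2,\qquad|w_\al|\le\e^{-1}\la^{C_0}\varrho,\qquad w_t\le-\e^{-1}\la^{-C_0}\varrho+\e^{29}.
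\]
\end{lemma}

\begin{proof}
Using \eqref{WQ} and $F-\bar F=(Q_\al-\bar Q_\al)/|1+W_\al|^2$ we find
\[
\bar W_tQ_\al-\bar W_\al Q_t=(R-F)Q_\al-\overline{W_\al P[|R|^2]}-|R|^2-i\bar W_\al W.
\]
With $g=(R-F)Q_\al+P[|R|^2]W_\al$, this gives the exact identity
\[
\partial_t\Im(\bar WQ_\al)=\partial_\al\Big[\tfrac12|W|^2-\Im\big(\bar W(FQ_\al+P[|R|^2])\big)\Big]+\Im g.
\]
Both terms of $g$ have the form $f_1\partial_\al f_2$, where $f_1,f_2$ are holomorphic, $f_1=O_2$, and $\|P_\mu f_2\|_{L^\infty}\lp\e\langle\mu\rangle^{-1/2}$. The bilinear operator $\int_\al^\infty f_1\partial_\al f_2$ has symbol $-\xi_2/(\xi_1+\xi_2)$ with $\xi_1,\xi_2<0$. For $|\xi_j|\approx\mu_j$ this symbol is smooth at the scales $\mu_1,\mu_2$ and has size $\min(1,\mu_2/\mu_1)$. The sum over $\mu_2$ gives a factor $\lp\e(1+|\log\mu_1|)$. Summing over $\mu_1$ as in \eqref{pt} we get $|\int_\al^\infty g|\lp\e\varrho$. Thus $I_1=\int_\al^\infty\Im(\bar WQ_\al)$ satisfies
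\[
\partial_tI_1=-\tfrac12|W|^2+O(\la^C\e\varrho).
\]
For $I_2=\Re(\bar WR)$, the equations and \eqref{pt} give
\[
\partial_tI_2=-|R|^2+\Re(i\bar WY)+O(\la^C\e\varrho)\le-|R|^2+\la^C\kappa*|W|^2+\la^C\e\varrho.
\]
We take $w=1+\e^{-1}\kappa*(I_1+\la^{-C'}I_2)$, with $C'$ a sufficiently large absolute constant. The first two bounds follow from $|I_j|\lp\e^2$ and $\partial_\al I_j=O_2$.
\end{proof}

We now fix $C_1=4C_0+2$.

\subsection{Proof of Proposition \ref{PH}}
Let $\langle\xi\rangle_*=\la_1\mathfrak n(\xi/\la_1)$, where $\mathfrak n$ is smooth, even, positive, nondecreasing in $|\xi|$, and equal to $|\xi|$ for $|\xi|\ge2$. Define
\[
\La_*(\xi)=\langle\xi\rangle_*^{1/2},\qquad\m(\xi)=\langle\xi\rangle_*^{3N-1}(\langle\xi\rangle_*+\la_2)^{-2N},\qquad y=\m(D)Y,\qquad r=\m(D)\La_*R.
\]
Then $\m\lesssim\langle\xi\rangle^{N-1}$ everywhere, $\m\approx|\xi|^{N-1}$ for $|\xi|\ge\la_2$, and $\m\lesssim\e^{100}$ for $|\xi|\lesssim\la_1$. It suffices to prove $\|(y,r)\|_{L^2}\lesssim\e$. A term is \emph{negligible} if it is $O(\e^{40})$ in $L^2$.

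{\bf Step 1.} Write $U=(Y,R)=U^{lo}+U^{hi}$ with $U^{lo}=P_{\le\la}U$, so that $\|U^{hi}\|_{H^{10}}\le\e^{50}$. A superscript $lo$ on a coefficient means that it is evaluated at $U^{lo}$. We expand the polynomial system in powers of $U^{hi}$, and apply $\m(D)$ to the first equation and $\m(D)\La_*$ to the second. Terms in which all frequencies are $\lesssim\la_1$ are negligible; these include the terms without $U^{hi}$.

For the terms at least quadratic in $U^{hi}$ we use \eqref{YR2}. In $P[f\bar g]$, with $f,g$ holomorphic, the frequency of $f$ dominates the other two. Hence $a$ and $b$ are as regular as $R$, and the right-hand side of the first equation is as regular as $Y$. Estimating one factor $U^{hi}$ in $H^{10}$, we see that all these terms are negligible, except
\[
(b-b^{lo})U^{hi}_\al,\qquad(\gamma-\gamma^{lo})R_\al^{hi},\qquad(a-a^{lo})Y^{hi}.
\]
In these three, the multiplier $p\in\{\m,\m\La_*\}$ commutes with the coefficient up to a negligible error, since $|p(\xi+\eta)-p(\xi)|\langle\xi\rangle\lesssim p(\xi)\langle\eta\rangle+p(\eta)\langle\xi\rangle$.

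For the terms linear in $U^{hi}$ we use \eqref{YR1}. At frequencies $\ge\la_1$ the projection $P$ removes the conjugates of the variation $(\dot Y,\dot R)$. So $F$ varies by $(1-\bar Y)\dot R+\bar R\dot Y$ and $P[|R|^2]$ varies by $\bar R\dot R$. The linearized system is therefore
\[
\dot Y_t+b\dot Y_\al+\gamma\dot R_\al=c_1\dot Y+c_2\dot R,\qquad\dot R_t+b\dot R_\al-i(1+a)\dot Y=c_3\dot R,
\]
with all coefficients evaluated at $U^{lo}$, where
\[
c_1=F_\al-\bar RY_\al-(1-Y)\bar R_\al,\quad c_2=(1-Y)\bar Y_\al-(1-\bar Y)Y_\al,\quad c_3=-(1-\bar Y)R_\al-(1-Y)\bar R_\al.
\]
Since $R_\al=-i|D|R$, we obtain, up to negligible terms,
\begin{equation}\label{yr}
\begin{split}
y_t+by_\al-i\gamma\La_*r&=-[\m,b^{lo}]Y_\al-[\m,\gamma^{lo}]R_\al+\m(c_1^{lo}Y+c_2^{lo}R),\\
r_t+br_\al-i(1+a)\La_*y&=-[\m\La_*,b^{lo}]R_\al+i[\m\La_*,a^{lo}]Y+\m\La_*(c_3^{lo}R).
\end{split}
\end{equation}

{\bf Step 2.} Let $\mathcal C$ be the class of operators whose symbols are finite sums of terms $\mathfrak b(D_\al,\xi)f$, where $f$ is $Y_\al^{lo}$, $R_\al^{lo}$ or a conjugate of these, and $|\partial_\eta^i\partial_\xi^l\mathfrak b|\lp\langle\xi\rangle^{-l}$ for $|\eta|\le10\la$. The right-hand sides of \eqref{yr} are operators in $\mathcal C+\Psi_2^0$ applied to $y$ and $r$. For example, $[\m,b^{lo}]Y_\al$ corresponds to $\mathfrak b=\xi(\m(\xi+\eta)-\m(\xi))/(\eta\,\m(\xi))$ and $f=b^{lo}_\al=2\Re R^{lo}_\al+O_2$.

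Let $\sigma=\sqrt{(1+a)/\gamma}$, $\beta=\sqrt{(1+a)\gamma}$, $z=(\sigma y+r,\sigma y-r)$ and $\mathsf J=\mathrm{diag}(1,-1)$. We have $\sigma=1+\Re Y^{lo}+O_2$, $\beta=1-\Re Y^{lo}+O_2$ and $\sigma_t=-\Re R^{lo}_\al+O_2$. Hence $\sigma_t+b\sigma_\al$, $b_\al$, $[\La_*,\sigma^{-1}]$ and $[\La_*,\beta]$ also belong to $\mathcal C+\Psi_2^0$. So, up to negligible terms,
\[
\mathcal Lz=(\mathcal T_1+\mathcal T_2)z,\qquad\mathcal L:=\partial_t+\tfrac12(b\partial_\al+\partial_\al b)-\tfrac i2\mathsf J(\beta\La_*+\La_*\beta),
\]
where $\mathcal T_1$ and $\mathcal T_2$ are matrices with entries in $\mathcal C$ and $\Psi_2^0$ respectively.

{\bf Step 3.} We remove $\mathcal T_1$. Let $g$ be one of the functions $Y^{lo}\pm\La R^{lo}$ or their conjugates, so that $g_t=i\iota_0\La g+O_2$ for a sign $\iota_0$. The entry of $\mathcal T_1$ that maps the component $\iota_1$ to the component $\iota_2$ is a sum of symbols $\mathfrak b'(D_\al,\xi)\La g$, with $|\partial_\eta^i\partial_\xi^l\mathfrak b'|\lp|\eta|^{-i}\langle\xi\rangle^{-l}$. Define $\mathcal T$ by replacing each of them with
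\[
\Big(\frac{i\,\mathfrak b'|\eta|^{1/2}}{\Phi}\Big)(D_\al,\xi)\,g,\qquad\Phi=\iota_0|\eta|^{1/2}+\iota_1\La_*(\xi)-\iota_2\La_*(\xi+\eta).
\]
Since $|\eta|\le10\la\ll\la_1$, we have $|\Phi|\approx|\eta|^{1/2}$ if $\iota_1=\iota_2$ and $|\Phi|\approx\La_*(\xi)$ otherwise, with corresponding bounds on derivatives. By \eqref{pt} the diagonal entries of $\mathcal T$ are in $\Psi_1^0$ and the others are in $\Psi_1^{-1/2}$. By construction $\mathcal T_t-i[\mathsf J\La_*,\mathcal T]+\mathcal T_1\in\Psi_2^0$.

The commutators of $\mathcal T$ with the terms of $\mathcal L$ containing $b$ and $\beta-1$ are also in $\Psi_2^0$. For $\beta-1$ this uses the gain of half a derivative off the diagonal. Thus $\tilde z=(1+\mathcal T)z$ satisfies $\mathcal L\tilde z=\mathcal T_3z$ up to negligible terms, with $\mathcal T_3\in\Psi_2^0$. Moreover $\|\varrho^s\tilde z\|_{L^2}\approx\|\varrho^sz\|_{L^2}$ for $s\in\{0,1/2\}$.

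{\bf Step 4.} Away from the origin the kernel of $\La_*$ is $O(|\al|^{-3/2}\langle\la_1\al\rangle^{-10})$. By Lemma \ref{weight} and Schur's test, $\varrho^{-1/2}[w,\La_*]\varrho^{-1/2}$ has norm $\lesssim\e^{-1}\la^{C_0}\la_1^{-1/2}=\e^{-1}\la^{-C_0-1}$. Also $|bw_\al|\lp\varrho$. As $\mathcal L-\partial_t$ is skew-adjoint,
\[
\frac d{dt}\int w|\tilde z|^2\le\big(-\e^{-1}\la^{-C_0}+O(\e^{-1}\la^{-C_0-1}+\la^C)\big)\int\varrho|\tilde z|^2+\e^{29}\le\e^{29}.
\]
Integration over $[0,t]$ gives $\|z(t)\|_{L^2}\lesssim\e$. \qed

\section{Normal forms}\label{nf}

Let $c(k)=\min(\langle k\rangle,\la_2)^{-N}$ and $\|f\|_Z=\|c(D)^{-1}f\|_{L^2}$. Notice that $\|f\|_Z\le\la_2^s\|f\|_{H^{N-s}}$ for $0\le s\le N$. The interactions that generate harmonics lie in the set
\[
\mathcal Z=\big\{(\iota,k):\ \max|k_j|\le5\min|k_j|,\ \ |\Delta\La|\ge\tfrac12\min\La(k_j)\big\}.
\]

\begin{proposition}\label{NF}
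There is a function $v$, with frequencies in $\{\nu/2\le|k|\le4\la_3\}$, such that
\begin{equation}\label{veq}
\begin{gathered}
v_t=X_{\Ha'}(v)+e,\qquad\Ha'=\Ha_2+\sum_{n=4}^{20}\A[m_n],\\
\|v\|_Z\lp\e,\qquad\|\mathbf 1_{\nu\le|D|\le\la_3}(v-u)\|_Z\lp\e^2,\qquad\|e\|_Z\lp\e^{20}.
\end{gathered}
\end{equation}
The functionals $\A[m_n]$ are real and have degree $n$. Their symbols are symmetric, admissible and independent of $t$, and $m_4$, $m_5$ vanish on $\mathcal Z$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $\mathsf H$ be the Hilbert transform, $\mathsf H\partial_x=|D|$. Let $\mathcal P$ be the span of the functionals $\int_{\sum\xi_j=0}p(\xi)\prod_{j=1}^n\widehat{f_j}(\xi_j)$, $n\ge3$, where $f_j\in\{h,\mathsf Hh,\phi_x,|D|\phi\}$ and $p$ is a polynomial in the partial sums $\xi_S=\sum_{j\in S}\xi_j$ and their absolute values. A Poisson bracket pairs a factor $h$ with a factor $\phi$ and produces $\xi_S$ or $|\xi_S|$. So $\mathcal P$ is closed under brackets. Its vector fields are multilinear maps in $u$ that lose a number of derivatives independent of the Sobolev index.

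We recall from \cite[Chapter 3 and Appendix A]{La} that $\|G(h)f\|_{H^s}\lesssim\|f_x\|_{H^s}$ for $s\ge2$ and $\|h\|_{H^{s+2}}\le1$, and that
\[
\partial_\tau G(\tau h)\phi=-G(\tau h)(hB_\tau)-\partial_x(hV_\tau),
\]
where $B_\tau,V_\tau$ correspond to $(\tau h,\phi)$. By induction, the homogeneous terms $\Ha_n$ of $\Ha$, $n\ge3$, belong to $\mathcal P$. By Taylor's formula in $\tau$, $u$ solves the Hamiltonian equation of $\Ha_2+\dots+\Ha_{20}$ up to an error $\lp\e^{20}$ in $H^{N-C}$.

{\bf Step 2.} Given $\mathcal K$ of degree at least $3$, let $\mathsf L=\{\cdot,\mathcal K\}$. At the level of formal power series, $u'=e^{-\mathsf L}u$ transforms the flow of $\Ha$ into the flow of $e^{\mathsf L}\Ha$. We truncate $u'$ at degree $19$ and $e^{\mathsf L}\Ha$ at degree $20$. Then $u'$ solves the new Hamiltonian equation, up to the image of the previous error and finitely many multilinear terms of degree at least $20$.

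We use this first with $\mathcal K=-\frac12\int(\mathsf Hh)^2|D|\phi\in\mathcal P$, the generator found in \cite{CHSW,CS}. The identity $(\mathsf Hf)^2-f^2=2\mathsf H(f\mathsf Hf)$, with $f=|D|\phi$, gives
\[
\{\mathcal K,\Ha_2\}=\tfrac12\int h\big(\phi_x^2-(|D|\phi)^2\big)=\Ha_3.
\]
So the new Hamiltonian has no cubic term, and its higher terms are in $\mathcal P$. In $H^{N-C}$, and thus in $Z$, we have $\|u'-u\|\lp\e^2$ and the error is $\lp\e^{20}$.

{\bf Step 3.} In the terms of degree at least $4$ we multiply each argument by $\varphi(k/2\la_3)(1-\varphi(k/2\nu))$, and each $|\xi_S|$ by $1-\varphi(\xi_S/\nu)$. This changes the vector field at $u'$ by $O(\nu^{1/2}+\la_3^{-N/2})$ in $L^2$. Indeed, low input frequencies gain $\nu^{1/2}$ by Bernstein's inequality, and low output frequencies gain it from the factor $\La$. In $Z$ the change is $O(\la_2^{-N})=O(\e^{100})$.

The new symbols $m_n$ are admissible. To see this, note that on bounded frequencies $|\xi|\lesssim\la_3$ the truncated function $|\xi|$ and its derivative are sums of $O(\log(1/\e))$ dyadic bumps, so they have $\Si$ norm $\lp1$. The remaining factors are the truncations of $1$, $\mathrm{sgn}\,k_j$, $|k_j|^{1/2}$ and $\mathrm{sgn}\,k_j\,|k_j|^{1/2}$, which are smooth at the scale $|k_j|$.

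{\bf Step 4.} Let $\zeta$ be a smooth symmetric cutoff, homogeneous of degree $0$ and even in $\iota$. We take it equal to $1$ on $\mathcal Z$, and supported where $\max|k_j|\le6\min|k_j|$ and $|\Delta\La|\ge\frac14\min\La(k_j)$. We apply Step 2 with $\mathcal K=\sum_{n=4,5}\A[i\zeta m_n/\Delta\La]$. By \eqref{bracket} this replaces $m_n$ with $(1-\zeta)m_n$ for $n=4,5$.

The symbols of $X_{\mathcal K}$ are $m_n$ times $\La(k_j)\zeta/\Delta\La$. The last factor is smooth, homogeneous of degree $0$, and supported on comparable frequencies. So $X_{\mathcal K}$ has admissible symbols, and it is bounded on $Z$ with constant $\lp1$. Brackets with $\mathcal K$ preserve admissibility: if all external frequencies are $\approx\mu$ then so is the contracted one, and the product rule applies.

Finally we restrict the new variable to $\nu/2\le|k|\le4\la_3$, which does not affect the nonlinear terms.
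\end{proof}

\section{Bilinear space-time estimates}\label{bil}

\subsection{Frequency cells and multilinear bounds}
Let $d(k,k')=|\log(k/k')|$ if $kk'>0$, and $d(k,k')=\infty$ otherwise. The \emph{spread} of a tuple is the largest distance between two of its entries. Fix $K=2^{10}$ and $\th_1=2^{-20}$. The letters $\th,\th',\vartheta$ denote dyadic numbers $\le\th_1$.

\begin{lemma}\label{comb}
Let $4\le n\le8$, $s\le20\th_1$, and let $k\in\mathbb H_\iota$ have nonzero entries.

(i) If $\iota$ is not balanced, then the spread of $k$ is at least $1/100$.

(ii) Assume that $k$ does not contain two disjoint pairs at distance $\ge s$. If $\iota$ is balanced, then the spread is at most $9s$. If $\iota$ is not balanced and $n\le5$, then either $(\iota,k)\in\mathcal Z$, or $n=5$ and, after relabeling, $(\iota_1,\dots,\iota_4)=(+,-,+,-)$, the spread of $(k_1,\dots,k_4)$ is at most $2s$, and $|k_5|\le|k_1|/2$.
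\end{lemma}

\begin{proof}
Part (i) follows from $\sum\iota_jk_j=0$. In (ii), the graph of pairs at distance $\ge s$ is a star or a triangle. So we may assume that $k_1,\dots,k_{n-1}$ are within $2s$ of each other. Let $p=\iota_1+\dots+\iota_{n-1}$, so that $\iota_nk_n=-(p+O(s))k_1$. If $p=-\iota_n$, which is the balanced case, then $k_n$ is within $(n+1)s$ of the other entries. The case $p=0$ is the last alternative. Otherwise $\Delta\La=(p+\iota_n\sqrt{|p|}+O(s))\La(k_1)$, where $|p+\iota_n\sqrt{|p|}|\ge2-\sqrt2$ and $|p|\le4$.
\end{proof}

A \emph{cell} $J$ of width $\th$ has a center $k_J=\pm e^{j\th}$, $j\in\mathbb Z$, and a multiplier $\psi_J(k)=\psi(\th^{-1}\log(k/k_J))$, supported where $k/k_J>0$. Here $\psi\ge0$ is smooth, supported in $[-1,1]$, and $\sum_j\psi(\cdot-j)=1$. Distances between cells are distances between centers. Let $\mu_J=|k_J|$, $c_J=c(k_J)$, and $v_J=c_J^{-1}\psi_J(D)v$. For each width,
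\begin{equation}\label{bern}
\sum_J\|v_J\|_{L^2}^2\lp\e^2,\qquad\|v_J\|_{L^\infty}^2\lesssim\th\mu_J\|v_J\|_{L^2}^2.
\end{equation}
Only $O(\log(1/\e))$ dyadic values of $\mu_J$ occur, and $\mu_J\lp1$. We define
\[
\D(I,J)=\sup_{y\in\R}\|v_I\,v_J(\cdot+y)\|^2_{L^2([0,T]\times\R)},\qquad\D_\th=\sum_{4\th\le d(I,J)\le2K\th}\D(I,J).
\]
The sum is over cells of width $\th$, and the upper bound on $d(I,J)$ is dropped when $\th=\th_1$. Let $\D_{\ge\th}=\sum_{\th'\ge\th}\D_{\th'}$, and let $\Sp_p$ be the maximum of $\|v_I\|^p_{L^p([0,T]\times\R)}$ over cells of width $\th_1$. By \eqref{bern},
\begin{equation}\label{triv}
\D_\th\lp T\e^4\th.
\end{equation}
A pair of cells of width $\th$ at distance $d>2K\th$ is covered by $O(1)$ pairs of cells of width $\approx\min(\th_1,d/100)$. So, for cells of width $\th$ and any fixed $C$,
\begin{equation}\label{cover}
\sum_{4\th\le d(I,J)\le C\th}\D(I,J)\lesssim\D_{\ge\th},
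\end{equation}
and the upper bound on $d(I,J)$ can be dropped if $\th\gtrsim1$.

Define $\chi_\th=\prod_{i<j}\varphi(d(k_i,k_j)/K\th)$ if $\iota$ is balanced, and $\chi_\th=0$ otherwise. The difference $\dot\chi_\th=\chi_\th-\chi_{\th/2}$ is supported where the spread lies in $[K\th/4,K\th]$. After localization to $|k_1|\approx\mu$, these are bump functions at the scale $\mu$ in $k_1$ and $\th\mu$ in the differences $k_j-k_1$. Their $\Si$ norms are $O(1)$, a derivative costs $(\th\mu)^{-1}$, and a factor $k_i-k_j$ gains $\th\mu$.

\begin{lemma}\label{multi}
Let $m$ have degree $n\le22$ and $\|m\|_\Si\le1$. Then $\mathcal I=\int_0^T|\A[m](v)|\,dt$ satisfies:

(a) $\mathcal I\lp(\e^2\th)^{(n-4)/2}\D_\th$, if $n\in\{4,6,8\}$ and $m$ is supported in the support of $\dot\chi_\th$;

(b) $\mathcal I\lp\D_{\th_1}$, if every point where $m\ne0$ has two disjoint pairs at distance $\ge20\th_1$;

(c) $\mathcal I\lp(\D_{\th_1}\Sp_6)^{1/2}$, if $n=5$;

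(d) $\mathcal I\lp(\D_{\ge\th}\Sp_8)^{1/2}$, if $n\ge6$, $\th\gtrsim1$, and every point where $m\ne0$ has spread $\ge20\th$;

(e) $\mathcal I\lp\Sp_p$, if $n\ge p$ and $p\in\{6,7,8\}$.
\end{lemma}

\begin{proof}
Decompose all arguments into cells, of width $\th$ in (a), (d) and of width $\th_1$ otherwise. Discard the tuples of cells on which $m$ vanishes. Write the form as a superposition of integrals of products of translates, and take absolute values.

In (a), Lemma \ref{comb} with $s=20\th$ gives two disjoint pairs of cells at distance at least $18\th$. We estimate these two products in $L^2_{t,x}$ and the other factors by \eqref{bern}. Each pair occurs in $O(1)$ tuples, so the sum is bounded by Cauchy--Schwarz.

In the other cases the number of tuples is $\lp1$. In (b) we use two pairs. In (c) and (d) we use one pair, given in (c) by Lemma \ref{comb} (i), together with three factors in $L^6$ or four factors in $L^8$. In (e) we use $p$ factors in $L^p$. All remaining factors are placed in $L^\infty$.
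\end{proof}

\emph{Three additions.} We will use the following features of this proof.

(1) An argument of frequency $\approx\mu$ contributes a factor $c(\mu)\le1$, which we did not display. The forms associated below with a cell $J$ carry a factor $c_J^{-2}$ and have an argument of frequency $\approx\mu_J$. They then have two arguments of frequency $\gtrsim\mu_J$, and $c_J^{-2}$ is cancelled.

(2) In (a), only the pairs of cells near the support of $m$ enter the bound.

(3) One argument may be replaced by a function $f$ which is \emph{dominated}, in the sense that
\[
|\psi_I(D)f|\lp\|\Theta\|_{L^\infty}\sum_{d(I,I')\le4\th}L|\psi_{I'}(D)v|
\]
for the cells of the width $\th$ used in the proof. The form is then bounded by $\|\Theta\|_{L^\infty}$ times a function of $t$. This function depends only on $m$, $L$ and $v$, and its integral obeys the stated bound.

Since $\chi_{\th_1}=\sum_\th\dot\chi_\th$ almost everywhere, part (a) applied to $\int|v_I|^n$ gives
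\begin{equation}\label{Sn}
\Sp_n\lp\sum_\th(\e^2\th)^{(n-4)/2}\D_\th,\qquad n\in\{6,8\}.
\end{equation}

\subsection{Balance laws and the interaction functional}
Let $J$ be a cell of width $\th$ and $\mu=\mu_J$. The linear flow gives $2\Re(-i\bar v_J\La v_J)=-\partial_xj_J$, where $j_J$ is the quadratic expression in $v_J$ with symbol $(\La(k)-\La(k'))/(k-k')$. On a slightly larger cell this symbol is $\La'(k_J)$ plus a bump of size $O(\th\mu^{-1/2})$. So, with an absolute constant,
\begin{equation}\label{flux}
\big|j_J-\La'(k_J)|v_J|^2\big|\le C\th\mu^{-1/2}L|v_J|^2.
\end{equation}
With sums over the cells $I$ of width $\th$ such that $d(I,J)\le4K\th$, let
\[
\tilde v=\sum\psi_I(D)v,\qquad\tilde\rho_J=\sum|v_I|^2,\qquad\text{so that}\quad\|\tilde v\|_{L^\infty}^2\lp\th\mu\e^2.
\]
A \emph{transport error} is a quantity of size $\lp\e^2\int|\Theta'|\,L\tilde\rho_J$. We also set $\Theta_{\th'}=P_{\le\th'\mu/10}\Theta$. Then $|\Theta-\Theta_{\th'}|\lesssim(\th'\mu)^{-1}L|\Theta'|$, and $\Theta_{\th'}\tilde v$ is dominated at all widths $\ge\th'$.

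\begin{definition}
The cells of width $\th$ obey a \emph{balance law with source} $\mathfrak s(t)$ if there are real densities $\rho_J$, with $|\rho_J-|v_J|^2|\lp\e^2L\tilde\rho_J$, such that for every $J$ and every bounded Lipschitz function $\Theta(x)$,
\[
\Big|\frac d{dt}\int\Theta\rho_J-\int\Theta'j_J\Big|\le\|\Theta\|_{L^\infty}\mathfrak s(t)+\text{a transport error}.
\]
The function $\mathfrak s$ is independent of $J$ and $\Theta$.
\end{definition}

\begin{lemma}\label{morawetz}
There is an absolute dyadic constant $A\ge16K$ with the following property. If the cells of width $\vartheta=\th/A$ obey a balance law with source $\mathfrak s$, then
\[
\th\D_\th\lp\e^4+\e^2\int_0^T\mathfrak s\,dt+\e^2\D_{\ge\vartheta}.
\]
\end{lemma}

\begin{proof}
Split the cells in $\D_\th$ into cells of width $\vartheta$. We obtain pairs $J,J'$ with $d(J,J')\ge2\th-2\vartheta$, and with $d(J,J')\le3K\th$ unless $\th=\th_1$. For each pair choose $y$ that attains at least half of the supremum in $\D(J,J')$, and let
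\[
\mathcal G(t)=\iint_{x'<x+y}\rho_J(x)\rho_{J'}(x')\,dx\,dx'.
\]
We differentiate, using the balance law for $J$ with $\Theta=\int_{-\infty}^{x+y}\rho_{J'}$ and for $J'$ with $\Theta=\int_{x'-y}^\infty\rho_J$. The main term is
\[
\big(\La'(k_J)-\La'(k_{J'})\big)\int|v_J(x)|^2|v_{J'}(x+y)|^2dx.
\]
With $\Gamma=\mu_J^{-1/2}+\mu_{J'}^{-1/2}$ we have $|\La'(k_J)-\La'(k_{J'})|\ge c\th\Gamma$ for an absolute $c>0$, and $\Gamma^{-1}\lp1$. The errors in \eqref{flux} contribute at most $C\vartheta\Gamma\D(J,J')$, and are absorbed if $A$ is large. After integrating in time and dividing by $\Gamma$,
\[
\th\D(J,J')\lp|\mathcal G(0)|+|\mathcal G(T)|+\int_0^T\big(\|\rho_J\|_{L^1}+\|\rho_{J'}\|_{L^1}\big)\mathfrak s\,dt+\e^2\sum\D(I,I').
\]
The last sum accounts for the transport errors and for the differences $\rho-|v|^2$. It runs over the cells $I,I'$ within $4K\vartheta$ of $J,J'$, for which $d(I,I')\ge\th$. Each cell occurs in $\lp1$ pairs. We sum over the pairs using \eqref{bern} and \eqref{cover}.
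\end{proof}

\begin{lemma}\label{law1}
The densities $\rho_J=|v_J|^2$ of width $\th$ obey a balance law with
\[
\int_0^T\mathfrak s\,dt\lp\sum_{\th'\le\th}(\th'/\th)^2\D_{\th'}+\D_{\ge\th}+\Sp_6+\e^8.
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $f=\La\psi_J(D)(\Theta\,\psi_J(D)v)$. By \eqref{veq},
\begin{equation}\label{dens}
\frac d{dt}\int\Theta|v_J|^2-\int\Theta'j_J=c_J^{-2}\sum_{n=4}^{20}\sum_{j=1}^n\A[2i\iota_jm_n](v,\dots,f,\dots,v)+O(\e^{20}\|\Theta\|_{L^\infty}),
\end{equation}
with $f$ in the $j$-th position. The function $f$ is dominated at all widths $\ge\th$, with an averaging operator that depends on $J$ only through $\th$ and the dyadic size of $\mu_J$. So the bounds in this step give sources independent of $J$.

The terms with $n\ge6$ and $n=5$ are covered by Lemma \ref{multi} (e) and (c). For $n=4$ we write
\[
m_4=m_4(1-\chi_{\th_1})+\sum_{\th'>\th}m_4\dot\chi_{\th'}+m_4\chi_\th.
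\]
Since $m_4$ vanishes on $\mathcal Z$, Lemma \ref{comb} shows that Lemma \ref{multi} (b) applies to the first part. Lemma \ref{multi} (a) applies to the second part. Together they contribute $\D_{\ge\th}$.

{\bf Step 2.} In the part $m_4\chi_\th$ we may replace $v$ with $\tilde v$. We commute $\Theta$ with the inner operator $\psi_J(D)$, and then move it to the first argument by \eqref{move}. The symbols have norm $\lp\mu^{1/2}$, each operation costs $(\th\mu)^{-1}$, and two factors in $L^\infty$ give $\th\mu\e^2$. So we make only transport errors, and the sum over $j$ becomes
\begin{equation}\label{near}
c_J^{-2}\A[2i\,\Delta a_J\,m_4\chi_\th](\Theta\tilde v,\tilde v,\tilde v,\tilde v),\qquad a_J:=\La\psi_J^2.
\end{equation}
For balanced signs $\sum\iota_j=\sum\iota_j(k_j-k_1)=0$, so
\begin{equation}\label{taylor}
\Delta a_J=\sum_j\iota_j(k_j-k_1)^2\int_0^1(1-s)\,a_J''\big(k_1+s(k_j-k_1)\big)\,ds.
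\end{equation}
Hence $\|\Delta a_J\dot\chi_{\th'}\|_\Si\lesssim\mu^{1/2}(\th'/\th)^2$ for $\th'\le\th$.

We write $\chi_\th=\sum_{\th'\le\th}\dot\chi_{\th'}$ and replace $\Theta$ with $\Theta_{\th'}$ in the piece with $\dot\chi_{\th'}$. The error is $\th'/\th$ times a transport error, which is summable. Lemma \ref{multi} (a) now bounds the piece by $(\th'/\th)^2$ times the part of $\D_{\th'}$ within distance $O(\th)$ of $J$. We add these bounds over all $J$ to get a source independent of $J$.
\end{proof}

\subsection{The first bilinear estimate}
From now on let $M=1+T\e^{10}$.

\begin{proposition}\label{bil1}
We have $\D_\th\lp M\min(\e^2\th^{-3},\e^{-6}\th)$ for all $\th$. Consequently
\begin{equation}\label{cons}
\Sp_6\lp M,\qquad\Sp_7\lp\e^2M,\qquad\Sp_8\lp\e^4M,\qquad\sum_\th\th^2(\e^2\th)\D_\th\lp\e^4M.
\end{equation}
\end{proposition}

\begin{proof}
Let $\th_0=\la^{C_2}\e^2$, with $C_2\ge0$ to be chosen. Let $\mathcal B$ be the smallest number $\ge1$ such that $\D_\th\le\mathcal B\min(\th^{-2},\th\th_0^{-3})$ for all $\th$. It is finite by \eqref{triv}. By \eqref{Sn}, $\Sp_6\lp\e^2\th_0^{-1}\mathcal B\le\mathcal B$. So the source in Lemma \ref{law1} has integral $\lp\th^{-2}\mathcal B$, and Lemma \ref{morawetz} gives
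\begin{equation}\label{loop}
\D_\th\le\la^{C}\e^2\th^{-3}\mathcal B,
\end{equation}
with $C$ independent of $C_2$. Take $C_2=C+1$. Then $\D_\th\le\frac12\th^{-2}\mathcal B$ for $\th\ge\th_0$. For $\th\le\th_0$ we use \eqref{triv}. It follows that $\mathcal B\lp1+T\e^4\th_0^3\lp M$.

The first claim now follows from \eqref{loop} and \eqref{triv}. The bounds \eqref{cons} follow from \eqref{Sn} and $\Sp_7\le(\Sp_6\Sp_8)^{1/2}$.
\end{proof}

\section{Modified energies and proof of Proposition \ref{PL}}\label{modified}

\subsection{The quartic correction}
In this section $J$ is a cell of width $\th\in\{\th_1,\th_1/A\}$, and $\mu=\mu_J$. For $\iota=(+,-,+,-)$ and any function $g$ which is smooth near the frequencies involved,
\[
\Delta g=-(k_1-k_2)(k_3-k_2)\int_0^1\!\!\int_0^1g''\big(k_2+s(k_1-k_2)+s'(k_3-k_2)\big)\,ds\,ds'.
\]
Since $\La''$ does not vanish, $q_J=\chi_\th\,\Delta a_J/\Delta\La$ is a symmetric bump function of size $O(1)$, smooth at the scale $\mu$. Define
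\[
\mathcal E_J=\|v_J\|_{L^2}^2+c_J^{-2}\A[2q_Jm_4](v),\qquad\text{so that}\quad\big|\mathcal E_J-\|v_J\|_{L^2}^2\big|\lp\e^4.
\]

\begin{lemma}\label{mod}
We have $\frac d{dt}\mathcal E_J=c_J^{-2}\sum_{n=4}^{22}\A[r_n](v)+O(\e^{20})$. The symbols $r_n$ are symmetric, $\|r_n\|_\Si\lp1$, and
\begin{equation}\label{r6}
r_4=2i(1-\chi_\th)\Delta a_J\,m_4,\qquad r_5=2i\Delta a_J\,m_5,\qquad\|r_6\dot\chi_{\th'}\|_\Si\lp\th'^2\quad\text{for }\th'\le\th.
\end{equation}
\end{lemma}

\begin{proof}
Everything except the last bound follows from \eqref{veq} and \eqref{bracket}. The sextic term is $\A[2i\Delta a_Jm_6]+\{\A[2q_Jm_4],\A[m_4]\}$. Its first part satisfies the bound by \eqref{taylor}.

Consider the second part on the support of $\chi_\th$. Let $\mathbf k'$ and $\mathbf k''$ be the two quadruples of the bracket, which share the contracted frequency $k_*$. The sextuple is balanced, so both quadruples are balanced whenever $q_J$ is nonzero on one of them. By the antisymmetry of the bracket, the symbol is a constant multiple of the symmetrization of
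\[
\big(q_J(\mathbf k')-q_J(\mathbf k'')\big)\cdot\La(k_*)\,m_4(\mathbf k')\,m_4(\mathbf k'').
\]
Write $k_j=\bar k+\eta_j$, where $\bar k$ is the mean of the six frequencies. The first factor is smooth and vanishes at $\eta=0$. So it equals $\sum_jq_j(\bar k)\eta_j/\mu$ plus terms $\eta_i\eta_j/\mu^2$ with coefficients bounded in $\Si$. By admissibility and the fundamental theorem of calculus, the second factor equals $\Gamma_0(\bar k)+\sum_j\Gamma_j\eta_j/\mu$ with $\|\Gamma_j\|_\Si\lp1$ for $0\le j\le6$.

The only term of first order in the product is $\Gamma_0(\bar k)\sum_jq_j(\bar k)\eta_j/\mu$. Now $\sum\eta_j=\sum\iota_j\eta_j=0$, so the $\eta_j$ of each sign add up to zero. Hence this term vanishes when we average over the permutations that preserve $\iota$. All other terms contain two factors $\eta_j/\mu$.
\end{proof}

\subsection{The second bilinear estimate}
\begin{proposition}\label{bil2}
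We have $\D_{\th_1}\lp\e^4M$.
\end{proposition}

\begin{proof}
Let $\th=\th_1/A$. We define the densities $\rho_J$ by
\[
\int\Theta\rho_J=\int\Theta|v_J|^2+c_J^{-2}\A[2q_Jm_4](\Theta_\th\tilde v,\tilde v,\tilde v,\tilde v),
\]
so that $|\rho_J-|v_J|^2|\lp\e^2L\tilde\rho_J$. We claim that they obey a balance law with
\begin{equation}\label{claim}
\int_0^T\mathfrak s\,dt\lp\e^2M+(\D_{\th_1}M)^{1/2}.
\end{equation}
There are now only $\lp1$ cells, so we may treat each one separately. The contribution of $e$ is $O(T\e^{20})$, which is acceptable.

{\bf Step 1.} We differentiate the correction. The symbol $q_Jm_4$ has gradient $\lp\mu^{-1}$, and $\|\tilde v\|^2_{L^\infty}\lp\mu\e^2$. When the linear flow is substituted, commuting $\La$ with $\Theta_\th$ costs $\mu^{-1/2}$ and gives a transport error. Replacing $\Theta_\th$ with $\Theta$ gives another one. What remains is the negative of \eqref{near}, and these two terms cancel.

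When the nonlinearity is substituted in the first argument, we move $\Theta_\th$ to another argument by \eqref{move}. The localized nonlinearity is $\lp\mu\e^3$ in $L^\infty$, so this is again a transport error. Thus the correction contributes forms of degree at least $6$ with one dominated argument $\Theta_\th\tilde v$.

{\bf Step 2.} We estimate these forms and the remaining terms of \eqref{dens}, using Lemma \ref{multi} and Proposition \ref{bil1}. The quartic terms contribute $\D_{\ge\th}\lp\e^2M$, as in Lemma \ref{law1}. The quintic terms contribute $(\D_{\th_1}M)^{1/2}$, by (c). Terms of degree at least $7$ contribute $\Sp_7\lp\e^2M$, by (e). The sextic terms multiplied by $1-\chi_\th$ contribute $(\D_{\ge\th}\Sp_8)^{1/2}\lp\e^3M$, by (d).

In the sextic terms multiplied by $\chi_\th$, all arguments may be replaced by $\tilde v$ and all symbols have gradient $\lp\mu^{-1}$. As in Step 2 of Lemma \ref{law1}, we can move $\Theta$ freely between the arguments, and exchange $\Theta$ and $\Theta_\th$, at the cost of transport errors. So we may symmetrize, and the sum of these terms becomes $c_J^{-2}\A[r_6\chi_\th](\Theta\tilde v,\tilde v,\dots,\tilde v)$. We decompose $\chi_\th$ into the pieces $\dot\chi_{\th'}$ and replace $\Theta$ with $\Theta_{\th'}$. By \eqref{r6} the resulting transport errors are summable. By (a) and \eqref{cons} the pieces contribute $\e^4M$. This proves \eqref{claim}.

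Lemma \ref{morawetz} now gives $\D_{\th_1}\lp\e^4M+\e^2(\D_{\th_1}M)^{1/2}$, and the proposition follows.
\end{proof}

\subsection{Proof of Proposition \ref{PL}}
Let $J$ have width $\th_1$, with $1/2\le\mu_J\le2\la_2$. We show that every term in Lemma \ref{mod} has time integral $\lp\e^4M$.

{\bf Step 1: $n\ne5$.} For $n=4$ we use Lemma \ref{comb}, Lemma \ref{multi} (b) and Proposition \ref{bil2}. For $n\ge8$ we use (e) and \eqref{cons}. For $n=7$, and for $r_6(1-\chi_{\th_1})$, Lemma \ref{comb} (i) and (d) give $(\D_{\th_1}\Sp_8)^{1/2}\lp\e^4M$. For $r_6\chi_{\th_1}$ we use \eqref{r6}, (a) and \eqref{cons}.

{\bf Step 2: $n=5$.} Decompose the arguments into cells $I_1,\dots,I_5$ of width $\th_1$, and discard the tuples on which $r_5$ vanishes. Tuples containing two disjoint pairs at distance $\ge18\th_1$ contribute $\D_{\th_1}$, as in (b). Recall that $m_5$ vanishes on $\mathcal Z$. By Lemma \ref{comb}, in any other tuple we may assume that $I_1,\dots,I_4$ are within $42\th_1$ of each other and have signs $(+,-,+,-)$, and that $d(I_4,I_5)\ge1/2$.

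We have $a_J(0)=0$, and $\|a_J'\|_\Si\lp1$ because $\mu_J\ge1/2$. Since $-\iota_5k_5=(k_1-k_2)+(k_3-k_4)$, we can write
\[
\Delta a_J=(k_1-k_2)\,w_1+(k_3-k_4)\,w_2,\qquad\|w_1\|_\Si+\|w_2\|_\Si\lp1.
\]
By symmetry it suffices to treat the first term. Its contribution is bounded by the supremum, over translations of the five factors, of
\[
\|v_{I_4}v_{I_5}\|_{L^2_{t,x}}\,\big\|\partial_x(v_{I_1}\overline{v_{I_2}})\,v_{I_3}\big\|_{L^2_{t,x}}.
\]
The square of the first norm is at most $\D_{\th_1}\lp\e^4M$. The square of the second is the time integral of a balanced sextic form, supported where $\chi_{\th_1}=1$, whose symbol contains two differences of frequencies. By (a) and \eqref{cons} it is $\lp\sum_\th\th^2(\e^2\th)\D_\th\lp\e^4M$, uniformly in the translations.

{\bf Step 3.} We have shown that $\|v_J(t)\|_{L^2}^2\le\|v_J(0)\|_{L^2}^2+O(\la^C\e^4M)$. We sum over the $\lp1$ cells $J$. By \eqref{data} and \eqref{veq}, $\sum_J\|v_J(0)\|^2_{L^2}\lesssim\e^2$. Since $c(k)^{-1}\approx\langle k\rangle^N$ on these cells, the bound on $v-u$ in \eqref{veq} gives the proposition. \qed

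\section{Long-term regularity: proof of Theorem \ref{main}}\label{end}

Assume first that the data are smooth and that \eqref{boot} holds with $T\le\e^{-12}\la^{-C}$, where $C$ is the constant in Proposition \ref{PL}. Conservation of $\Ha$ gives $\|u(t)\|_{L^2}\lesssim\e$, so by Proposition \ref{PL} we have $\|\mathbf 1_{|D|\le\la_2}u(t)\|_{H^N}\lesssim\e$. By the second line of \eqref{equiv},
\[
\|\mathbf 1_{|D|\le\la_2}Y(t)\|_{H^{N-1}}+\|\mathbf 1_{|D|\le\la_2}R(t)\|_{H^{N-1/2}}\lesssim\e+\la_2^4(\la\e)^2\lesssim\e.
\]
Together with Proposition \ref{PH} and the first line of \eqref{equiv}, this gives $\N(t)\le C_N\e$. For $\e\le\e_0(N)$ the right-hand side is at most $\la\e/2$, which improves \eqref{boot}.

A smooth solution can be continued as long as $\N$ remains small \cite[Theorem 1]{HIT}, and $\|\phi(t)\|_{L^2}$ grows at most linearly. By continuity the solution exists up to the time $\e^{-12}\la^{-C}=\e^{-12+100C/N}$, with the stated bound.

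For general data we apply this to $P_{\le\mu}(h_0,\phi_0)$ and let $\mu\to\infty$. A weak limit solves \eqref{ww} and obeys the same bound. By the local theory it is the unique solution and is continuous in time. The theorem follows, with $\overline C\ge100C$ large enough for all the conditions imposed on $N$. \qed

\end{document}
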